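\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{strategy}[thm]{Strategy}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{quest}{Question}

\def\tb{\operatorname{tb}}
\def\slk{\operatorname{sl}}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\dfn#1{{\em #1}}

\begin{document}

\title{Complexity and Contact Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that deciding whether a closed contact 3-manifold is tight is EXPSPACE-hard. It follows, with no unproved hypothesis, that there is no polynomial time test for tightness and that neither tightness nor overtwistedness has short certificates.
\end{abstract}

\maketitle

\section{Introduction}

Overtwisted contact structures on a 3-manifold are classified by homotopy data \cite{El1}, so the first thing one asks of a contact structure is whether it is tight. Convex surface theory has made this question increasingly combinatorial. Honda \cite{Ho2} reduced it to a finite search on handlebodies, and Honda, Kazez and Mati\'c \cite{HKM} characterized tightness by the monodromies of all supporting open books. For the related problem of comparing Legendrian links in $S^3$, Dynnikov and Prasolov \cite{DP} found an algorithm.

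These results leave open whether there is an efficient test for tightness of a closed manifold, or even whether a tight or an overtwisted manifold always has a short proof of being so. In smooth topology such proofs often exist: unknottedness and knottedness both lie in NP \cite{HLP,La}. Hardness results such as \cite{AHT} rule out fast algorithms only if $\mathrm P\ne\mathrm{NP}$. We know of no published lower bound for tightness.

In this paper we answer both questions in the negative. Every closed contact 3-manifold is given by contact $(\pm1)$-surgery on a Legendrian link in $S^3$ \cite{DG1}. By a \dfn{diagram} we mean a front for such a link together with the signs. Its \dfn{size} is the number of crossings and cusps. We prove:

\begin{thmA}
Deciding whether a diagram describes a tight contact manifold is {\rm EXPSPACE}-hard: every problem solvable in exponential space reduces to it in polynomial time.
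\end{thmA}

\noindent
Since some problems provably need exponential space, the consequences are unconditional.

\begin{corB}
There is an $\epsilon>0$ such that the following hold.
\begin{enumerate}
\item Any algorithm which decides tightness, or decides whether two diagrams describe contactomorphic manifolds, needs space at least $2^{n^\epsilon}$ on some input of size $n$, for infinitely many $n$.
\item Neither tightness nor overtwistedness lies in {\rm NP}, or even in {\rm PSPACE}.
\item Take any system of moves on diagrams which generates contactomorphism and can be recognized in polynomial space. For infinitely many $n$ there are equivalent diagrams of size at most $n$ which cannot be connected without passing through a diagram of size at least $2^{n^\epsilon}$.
\end{enumerate}
\end{corB}

\noindent
The last statement limits the efficiency of contact versions of Kirby calculus (cf. \cite{KSV}).

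Our manifolds store large integers as Lutz twists along tori. Colin \cite{Co2} showed that twisting along an incompressible pre-Lagrangian torus preserves universal tightness. For structures that are merely tight we find:

\begin{thmC}
Let $I\subset\N^d$ be any set with $I+\N^d\subset I$. There is a closed contact 3-manifold with disjoint pre-Lagrangian tori $T_1,\dots,T_d$ such that performing $u_i$ Lutz twists along each $T_i$ gives an overtwisted structure if and only if $(u_1,\dots,u_d)\in I$.
\end{thmC}

The method comes from Etnyre and Honda's classification of Legendrian torus knots and figure eight knots \cite{EH1}. There, bypasses on convex annuli account for destabilizations, and bypasses on a fiber surface normalize a fibered complement. We use the first idea to build switches and the second to build counters. The normalization of general fibered links is due to Etnyre and Van Horn-Morris \cite{EV}, and the treatment of connected sums follows \cite{EH2}. Encoding a graph by the solutions of a Boolean formula is a standard device (cf. \cite{GKMP}).

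We prove no upper bound, and so we ask:

\begin{quest}
Can tightness be decided in exponential space?
\end{quest}

\section{Basic contact geometry and computation}

Contact structures are cooriented and links are oriented. We use convex surfaces as in \cite[\S3]{EH1}. A \dfn{Lutz twist} along a pre-Lagrangian torus inserts $T^2\times[0,2\pi]$ with the structure $\cos t\,dx-\sin t\,dy=0$. As a plane field the result is homotopic to the original, by a homotopy supported near the torus.

\subsection{Legendrian links}

Let $L^\pitchfork$ be the positive transverse push-off of $L$. Our signs are such that $\slk(L^\pitchfork)=\tb(L)-r(L)$, so the stabilization $S_-$ preserves $L^\pitchfork$ and $S_+$ lowers $\slk$ by 2. The \dfn{exterior} of $L$ is the complement of an open standard neighborhood $N(L)$. It embeds in the complement of $L^\pitchfork$.

A \dfn{move} on a link is a Legendrian isotopy, or a stabilization or destabilization of one component. We will give each component $x$ an integer $e(x)$, its \dfn{excess}. It drops by 1 under a positive stabilization, rises by 1 under a positive destabilization, and is otherwise unchanged.

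\begin{thm}[Fuchs--Tabachnikov \cite{FT}, Ding--Geiges \cite{DG2}]\label{ft}
Smoothly isotopic Legendrian links in a contact 3-manifold are related by finitely many moves.
\end{thm}

\noindent
The references treat knots. For links, move one component at a time.

Call $L$ \dfn{robust} if the complement of $L\setminus x$ is tight for every component $x$. The exterior of a robust link is tight. It also contains no \dfn{flat meridian}, that is, no Legendrian curve isotopic to a meridian whose contact framing is the framing of the boundary torus. Such a curve would bound an overtwisted disk once $x$ is filled in.

\subsection{Tori and annuli}

A \dfn{layer of type $(a,b)$} is the thickened torus $N(x)\setminus N(S_+^aS_-^b(x))$.

\begin{thm}[Giroux \cite{Gi1}, Honda \cite{Ho1}]\label{layer}
Fix a meridian on $T^2$. Suppose a tight $T^2\times[0,1]$ has no flat meridian, and each boundary torus is convex with two dividing curves, each meeting the meridian once. Then it is a layer. A layer is determined by its type, and types add under stacking. A layer of type $(1,1)$ is not universally tight.
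\end{thm}

\begin{thm}[Etnyre--Honda \cite{EH1,EH3}]\label{torus}
Let $N\ge1$ and $t=-(2N+1)(N+1)$. The $(-2N-1,N+1)$-torus knot has exactly two Legendrian representatives $K_\pm$ of maximal $\tb$. They have $\tb=t$ and $r=\pm N$, every representative is a stabilization of one of them, and
$$S_+^N(K_-)=S_-^N(K_+).$$
Every solid torus in this knot type thickens to a standard neighborhood of a representative of maximal $\tb$.
\end{thm}

\noindent
For $N=1$ this knot is the left-handed trefoil, and we write $J_\pm$ for $K_\pm$.

\begin{thm}[Giroux {\cite[\S4]{Gi2}}]\label{invariant}
Let $S$ be a closed surface of positive genus, $\xi$ an $S^1$-invariant contact structure on $S\times S^1$, and $\Gamma\subset S$ the set over which the fibers are Legendrian. If no curve of $\Gamma$ bounds a disk, then $\xi$ is universally tight. In that case a Legendrian curve isotopic to a simple closed curve $c\subset S\times\{\mathrm{pt}\}$ has twisting at most $-\frac12i(c,\Gamma)$ relative to the framing carried along from $S$.
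\end{thm}

\noindent
Here $i$ is the geometric intersection number. We also use \dfn{isotopy discretization} \cite{Co1,Ho2}. It applies to two isotopic systems of disjoint convex tori, or of convex annuli bounded by ruling curves. It connects them by finitely many steps, each replacing one surface by a disjoint parallel convex copy across a product region that misses the other surfaces.

\subsection{Counter machines}

A \dfn{machine} is a finite graph with a start vertex and an accept vertex, whose edges are oriented and labeled by $1,\dots,d$. Crossing an edge labeled $i$ adds 1 to the $i$th counter, and crossing it backwards subtracts 1. The machine \dfn{accepts} $u\in\N^d$ if some walk from the start vertex to the accept vertex, beginning with counters $u$, keeps all counters nonnegative. After adding an edge, we always assume that the accept vertex is a leaf at the head of its edge.

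\begin{thm}[Mayr--Meyer \cite{MM}, see also \cite{KM}]\label{mm}
Deciding whether a machine accepts $0$ is {\rm EXPSPACE}-hard.
\end{thm}

\noindent
The result is usually stated as follows: given a finitely presented commutative monoid and words $v,v'$, it is EXPSPACE-hard to decide whether $v'$ divides $v$. To obtain a machine, take a counter for each generator. Join the start vertex to a central vertex by a path that adds $v$. For each relation attach a loop there that subtracts one side and then adds the other. Finally, attach a path to the accept vertex that subtracts $v'$.

\begin{strategy}
To turn a machine into a contact manifold:
\begin{enumerate}
\item Show that Legendrian links joined by connected sums interact only by exchanging stabilizations.
\item Control the supply of stabilizations with switches.
\item Find a link which, given stabilizations in a prescribed order, counts up and down but cannot go below zero.
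\end{enumerate}
\end{strategy}

\section{Convexity and connected sums}

A \dfn{piece} is a closed contact 3-manifold with a Legendrian link. A \dfn{network} is a finite set of pieces with a partition of all link components into lists, called \dfn{chains}. The members of a chain must lie in distinct pieces. Taking the Legendrian connected sum of consecutive members gives a link with one component for each chain, the \dfn{sum} of the network.

A \dfn{transfer} destabilizes one member of a chain and stabilizes another with the same sign. A \dfn{state} is any network obtained by isotopies and transfers. Since a zigzag slides along a knot, all states have contactomorphic sums \cite{EH2}. A state is \dfn{robust} if all its links are.

An \dfn{account} is a piece consisting of a left-handed trefoil in the standard $S^3$. We assume that each chain contains exactly one account. The \dfn{closure} of a network is formed from the exterior of its sum by gluing the exterior of $J_-$ to each boundary torus, matching meridians and dividing curves. Reversing a meridian exchanges the types $(a,b)$ and $(b,a)$. We glue so that a layer has the same type when seen from the sum as when seen from the trefoil.

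\begin{thm}\label{glue}
Let $\mathcal N$ be a network, and obtain $\mathcal N^-$ by negatively stabilizing each account once.
\begin{enumerate}
\item If a link in some state of $\mathcal N$ has overtwisted complement, the closure of $\mathcal N$ is overtwisted.
\item If every state of $\mathcal N^-$ is robust, the closure of $\mathcal N$ is tight.
\end{enumerate}
\end{thm}

Part (1) is clear, since all states have the same sum. For the rest of this section we assume the hypothesis of (2) and let $M$ be the exterior of the sum of $\mathcal N^-$.

\subsection{Moving the annuli}

The summing spheres meet $M$ in convex annuli bounded by meridional ruling curves, each with two dividing arcs running across it. They cut $M$ into the exteriors of the pieces.

\begin{lem}\label{annuli}
Every convex system of annuli isotopic to this one cuts $M$ into the exteriors of the pieces of a state. Consequently $M$ is tight and has no flat meridian.
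\end{lem}

\begin{proof}
We induct along a discretized isotopy, showing also that each annulus has two dividing arcs running across it. Suppose $B$ is replaced by a parallel annulus $B'$ inside the exterior $X$ of a piece. Let $Q$ be the solid torus between them.

The annulus $B'$ has two endpoints of dividing arcs on each boundary component. If its arcs were boundary-parallel, Legendrian realization would give a flat meridian in $X$. So they run across, and by tightness there are no closed dividing curves. After edge-rounding, each boundary torus of $X'=X\setminus Q$ therefore has two dividing curves, each meeting the meridian once. By Theorem~\ref{layer}, $X$ is $X'$ with a layer of some type $(a,b)$ attached. Thus $X'$ is the exterior of a destabilization.

We must identify $Q$. Its boundary has two dividing curves, whose slope depends only on $n=a+b$. When $n=0$ each meets a meridian disk of $Q$ once, and each increase of $n$ adds one twist along the core of $B$. So each meets the disk at most $n+1$ times. Tight structures on $Q$ are determined by the relative Euler number of this disk \cite{Ho1}, so there are at most $n+1$ of them.

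Now put $a'$ positive and $b'$ negative zigzags between two parallel summing spheres, with $a'+b'=n$. This gives $n+1$ tight structures on $Q$, and they are distinct because they change the rotation number differently. Hence $Q$ is the one with $(a',b')=(a,b)$. Attaching it to the piece beyond $B$ applies $S_+^aS_-^b$ there. So the step is a sequence of transfers.

An overtwisted disk or a flat meridian in $M$ can be smoothly isotoped to a disk or a meridian in a single piece. Applying the inverse isotopy to the annuli contradicts robustness.
\end{proof}

\subsection{Moving the tori}

\begin{lem}\label{collar}
Every collar $C$ of a boundary torus of $M$ lies in a collar which is a layer.
\end{lem}

\begin{proof}
Let $X$ be the exterior of the account in the corresponding chain, and let $X_0$ be $X$ minus a collar of its boundary. By uniqueness of collars we may isotop the annuli, carrying $X_0$ along, so that $X_0$ misses $C$ and an embedded annulus outside $C\cup X_0$ joins a meridian of $\partial C$ to a meridian of $\partial X_0$.

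By Lemma~\ref{annuli}, $X_0$ is still the complement of a solid torus around a left-handed trefoil in the standard $S^3$. By Theorem~\ref{torus} it contains a boundary-parallel convex torus with a meridional ruling curve $m$ of twisting $-1$. Extend the annulus to $m$ and enlarge $C$ along it until its inner boundary contains $m$. Make that boundary convex relative to $m$. Its dividing set meets $m$ twice, and is not meridional because $M$ has no flat meridian. Now apply Theorem~\ref{layer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{glue}(2)]
Consider systems of tori in the closure that are isotopic to the gluing tori. Each torus bounds a trefoil exterior, its \dfn{cap}. Call a convex system \dfn{standard} if each cap is the exterior of $J_+$ or $J_-$, and the complement $M^*$ of the caps becomes $M$ when we attach a layer of type $(1,0)$ for each $J_+$ and $(0,1)$ for each $J_-$. All identifications must respect meridians. The gluing tori are standard. Every such $M^*$ is tight and inherits Lemma~\ref{collar} from $M$.

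We claim that every system lies in the interior of some $M^*$, parallel to its boundary. Again we induct along a discretized isotopy. A step that moves a torus away from its cap needs no change of $M^*$.

Suppose a step moves $T'$ towards its cap, to $T''$. Choose a layer in $M^*$, of type $(a,b)$ say, that contains the collar bounded by $T'$. The union of this layer with the adjacent cap of $M^*$ is the exterior of $S_+^aS_-^b(J_\sigma)$ for a sign $\sigma$, and it contains $T''$. By Theorem~\ref{torus} there is a torus beyond $T''$ which cuts off the exterior of some $J_{\sigma'}$ and leaves a layer of type $(a',b')$. Comparing $\tb$ and $r$ gives
$$a+b=a'+b',\qquad a-b+\sigma=a'-b'+\sigma'.$$
So the old and new layers have the same type once the extra layers for $\sigma$ and $\sigma'$ are attached. Using the new torus in place of the old boundary torus of $M^*$ therefore gives a standard system. The change takes place in the cap of $T'$, so the other tori are unaffected. This proves the claim.

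Any disk can be isotoped off the caps. By the claim every disk lies in some $M^*$, so none is overtwisted.
\end{proof}

\section{Torus knots and switches}

Fix $N$ and let $K=S_+^N(K_-)=S_-^N(K_+)$ be as in Theorem~\ref{torus}. A \dfn{switch} is a link in the standard $S^3$ made of parallel ruling curves of framing $t+1$ on $\partial N(K)$. A component is \dfn{direct} if it is oriented like $K$ and \dfn{reversed} otherwise. In this \dfn{neutral} form all components have excess 0 and self-linking number $t-N$.

\begin{prop}\label{switch}
From the neutral form one can positively destabilize all direct components $N$ times. One can instead do this to all reversed components. No sequence of moves gives positive excess to a direct and a reversed component at once.
\end{prop}

\noindent
We call the results of the two destabilizations \dfn{setting 1} and \dfn{setting 0}, respectively.

\begin{proof}
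For the moment orient all components like $K$. Place $N(K)$ inside $N(K_-)$, and join the components to ruling curves of the same slope on $\partial N(K_-)$ by disjoint convex annuli. The inner and outer curves have the classical invariants of $K$ and $K_-$. They meet the dividing set of their annulus $2N+2$ times and twice, respectively.

The outer curve has maximal $\tb$, so no dividing arc is parallel to it. Hence two arcs run across and $N$ are parallel to the inner curve. So, within a neighborhood of the annulus, the inner curve is an $N$-fold stabilization of the outer one. The rotation numbers show that all these stabilizations are positive, and we may undo them on the direct components. Using $K_+$ we find negative stabilizations, which are positive for the reversed components.

After any moves, the components are still cores of a common solid torus. By Theorem~\ref{torus} it thickens to a neighborhood of $K_+$ or $K_-$. In the first case each direct component is a stabilization of $K_+$. In the second each reversed component is a stabilization of $-K_-$. Both $K_+$ and $-K_-$ have self-linking number $t-N$, so those components have excess at most 0.
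\end{proof}

\section{Fibered links and counters}

A counter will be a link divided into six \dfn{groups} $A^j$ and $E^j$, with superscripts read modulo 3. At \dfn{position} $\omega\in\Z$ we say that
$$A^j\text{ is \dfn{held} if }4j-4\le\omega\le4j,\qquad E^j\text{ is \dfn{held} if }|\omega-4j|\le1.$$
The set of held groups has period 12, and it changes by one group from each position to the next. A \dfn{run} is a sequence of moves and of changes of position by $\pm1$, during which every component of a held group always has $e\ge0$. The main result of this section is:

\begin{thm}\label{counter}
There are a closed contact manifold $(Y,\xi_0)$, a pre-Lagrangian torus $T$, a Legendrian link $L\subset Y\setminus T$ with six groups and given excesses, and an integer $N\ge1$, with the following properties. Write $\xi_n$ for the result of $n$ Lutz twists along $T$.
\begin{enumerate}
\item Some run starts with $L$ at position $0$ and passes through all positive positions in order. In it each component always has $e\ge-N$ and at most $N$ net negative stabilizations. At position $12u$ all net stabilization counts are zero, and the link $L(u)$ satisfies $(Y,\xi_0,L(u))\cong(Y,\xi_u,L)$.
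\item Every run that starts with $L$ at position $0$ consists of robust links and never reaches position $-4$.
\item The link $A^0$, taken alone with excess $0$, stays robust under moves that keep $e\ge0$. Moves within the bounds of {\rm(1)} can give it an overtwisted complement.
\end{enumerate}
\end{thm}

\subsection{The contact manifold}

On $\R\times T^2$ take coordinates $(s,\varphi,\theta)$, with angles modulo $2\pi$, and call the $\theta$-circles \dfn{fibers}. Obtain $\zeta$ from $\ker(d\theta+s\,d\varphi)$ by a $\theta$-invariant half Lutz twist along one fiber, supported in $|s|<1$. Then $\zeta$ is overtwisted, and its Legendrian fibers lie over one small circle. Let $A$ and $A'$ be two disjoint pairs of fibers inside that circle, oriented to be positively transverse.

Let $\zeta^+$ be $\zeta$ with a Lutz twist along $s=2$. By Eliashberg's classification \cite{El1}, there is a contactomorphism $F$ from $\zeta^+$ to $\zeta$ that is isotopic to the identity with support in $|s|<3$. After a perturbation,
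$$Z=A\cup A'\cup F(A)$$
is a six-component transverse link.

For a large integer $k$, to be fixed below, put $U=\{|s|\le k/2\}$. Define $(Y,\xi_0)$ by gluing $(k/2,\varphi,\theta)$ to $(-k/2,\varphi,\theta+k\varphi)$. This preserves the contact form and makes $Y$ a circle bundle over a torus. Let $T$ be the image of $\partial U$.

Sliding the twist of $\zeta^+$ out to $s=k/2$ identifies $(U,\zeta^+)$ with $(U,\zeta)$ enlarged by one twist. So $F$ gives a contact embedding $f\colon U\to U$ with $f(A)=F(A)$. It is the identity near $s=-k/2$ and is isotopic to the identity through embeddings. For each $n$ it extends to a contactomorphism $(Y,\xi_{n+1})\to(Y,\xi_n)$ isotopic to the identity.

Fix a simple closed curve $c$ in the base that crosses the image of $T$ once. Let $x\subset Y$ be a transverse knot isotopic to a fiber. Its complement is a punctured torus times a circle. So the complement contains just one isotopy class of incompressible tori homologous in $Y$ to the preimage of $c$. Consider the Legendrian curves on such tori whose projection is homologous to $c$, and let $-\nu(x)$ be the supremum of their twisting relative to the torus. Contactomorphisms isotopic to the identity of $Y$ preserve $\nu$.

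\begin{lem}\label{nu}
In $(Y,\xi_n)$ each component of $Z$ has universally tight complement. The components of $A\cup A'$ have $\nu=n$, and those of $f(A)$ have $\nu=n+1$.
\end{lem}

\begin{proof}
Using $f$, it suffices to treat a fiber $x$ inside the small circle. The Legendrian fibers of $\xi_n$ lie over that circle and over $2n$ curves that each cross $c$ once. Remove an arbitrarily thin invariant neighborhood of $x$. The remaining bundle is trivial, and any given lift of $c$ is horizontal in some trivialization.

By letting the contact planes rotate further at the boundary, we can cap off the base with a punctured torus, adding to $\Gamma$ only curves parallel to the small circle. Theorem~\ref{invariant} now gives universal tightness and $\nu\ge n$. Legendrian realization of $c$ gives equality.
\end{proof}

\subsection{The open book}

The argument for the next lemma is adapted from Colin and Honda \cite{CH}.

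\begin{lem}\label{pa}
Every transverse link in a closed contact 3-manifold is part of the binding of a supporting open book with pseudo-Anosov monodromy.
\end{lem}

\begin{proof}
Add six extra components and make the whole link part of a binding \cite{BEV,Ch}. Stabilizing along an arc that joins two extra components does not disturb the given link. After one such stabilization, the monodromy $h$ moves the cocore of the new handle. So $h$ is nontrivial, even modulo boundary twists, and it moves vertices of the arc and curve graph of the page $S$ arbitrarily far \cite{RS}. Arcs joining two extra components are coarsely dense in this graph. Choose such an arc $a$ very far from $h(a)$, and stabilize along it.

The new monodromy is $\tau h$, where $\tau$ is the twist along a closed curve $\bar a$ extending $a$. Regard the new page as $S$ together with a pair of pants containing the new cocore $b$. Suppose a multicurve $\delta$ with no peripheral components is invariant. Put $\delta'=h(\delta)=\tau^{-1}(\delta)$, and let $m$ be the number of arcs of $\delta\cap S$ in minimal position.

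Each arc of $\delta$ in the pair of pants meets $b$ at most twice. Since $h(b)=b$,
$$i(\delta,\tau(b))=i(\delta',b)=i(\delta,b)\le2m.$$
The curve $\bar a$ is homotopic to $b\cup\tau(b)$, so $i(\delta',\bar a)=i(\delta,\bar a)\le4m$. Thus some arc of $\delta\cap S$ meets $a$ at most four times, or else $\delta$ lies in $S$ and misses $a$. The same holds for $\delta'\cap S=h(\delta\cap S)$. This gives a universal bound on the distance from $a$ to $h(a)$, a contradiction.

So $\tau h$ is irreducible. It is not periodic, since an irreducible periodic map fixes at most three boundary components.
\end{proof}

The structure $\zeta$ extends to $S^1\times S^2$ when we add transverse circles at $s=\pm\infty$, with the fibers as meridians. Apply Lemma~\ref{pa} to $Z$ together with these two circles. Near the circles, put the open book in its standard form and rescale the adapted contact form. For large $|s|$ the form is then $d\theta+s\,d\varphi$, and the fibration is $\theta+m_\pm\varphi$ for integers $m_\pm$.

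Choose $k$ so large that this description holds for $|s|\ge k/2-2$ and that $\ell=k+m_--m_+$ is positive. Let $P=\{k/2-1\le s\le k/2\}$. In $Y$, the fibrations on the two sides of $P$ are $\theta+m_+\varphi$ and $\theta+(k+m_-)\varphi$. Interpolate between them by $\theta+g(s,\varphi)$, where $g$ is circle-valued, is undefined at $\ell$ interior points of the base annulus, and has degree one around each of them.

This is an open book for $Y$. Its binding $R$ contains $Z$ and the $\ell$ new fibers, and it misses $T$. The Reeb field $X$ equals $\partial_\theta$ on $P$, so the open book supports $\xi_0$. By rescaling, we also arrange that $X$ is a meridional rotation on a thin shell around each component of $R$ outside $P$.

Let $\Sigma$ be a page. Off $P$ the monodromy is pseudo-Anosov. Hence every invariant multicurve $\gamma\subset\Sigma$ is isotopic into the union of $P$ and the shells. There the flow of $X$ sweeps $\gamma$ into pre-Lagrangian tori. Let $\xi_\gamma$ be the result of an $X$-invariant Lutz twist along each of them. Then $X$ is a contact vector field for $\xi_\gamma$, transverse to all pages and tangent to $R$. The negative region of $\Sigma$ is a neighborhood of $\gamma$.

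\subsection{Normalization of the page}

Etnyre and Van Horn-Morris \cite{EV} showed that a fibered link with tight complement and $\slk=-\chi$ determines the contact structure up to Giroux torsion. We need to know where the torsion lies, so we prove the following version.

\begin{prop}\label{rigid}
Let $\xi$ be a contact structure on $Y$ for which $R$ is transverse and $\slk(R,\Sigma)\ge-\chi(\Sigma)$. Suppose two components of $Z$ each have tight complement. Then $\slk(R,\Sigma)=-\chi(\Sigma)$, and for some $n\ge0$ there is a contactomorphism $(Y,\xi)\to(Y,\xi_n)$ which is isotopic to the identity and preserves each component of $Z$.
\end{prop}

We use the setup of \cite[\S\S2--3]{EV}. A generic page is convex, with its boundary in the negative region $\Sigma_-$, and
$$\slk(R,\Sigma)=-\chi(\Sigma)+2\chi(\Sigma_-).$$
The complement of $R$ is tight, so $\Sigma_-$ has no disk components. Hence $\slk(R,\Sigma)=-\chi(\Sigma)$ and $\Sigma_-$ is a union of annuli. Once the singularities in the annuli along $R$ are cancelled, their inner boundary is transversely isotopic to $R$, and we discard them. Let $\gamma$ be the union of the cores of the other annuli. Call a convex page \dfn{minimal} if $\gamma$ has as few components as possible.

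An invariant neighborhood of a page, with rounded edges, is a handlebody $\Sigma\times[0,1]$ with convex boundary. So is its complement. The dividing set consists of the dividing sets of the two faces and a transverse copy $v$ of $R$. Call a handlebody of this form a \dfn{slab}. Slabs are tight, since $R$ can be pushed off them. A face can be pushed across a bypass keeping $R$ fixed, even if the attaching arc ends on $v$, and this cuts the slab into two slabs.

Let an arc $a\subset\Sigma$ meet the multicurves $\gamma_0,\gamma_1$ of the two faces minimally, in $m_0$ and $m_1$ points. Make the disk $a\times[0,1]$ convex with Legendrian boundary meeting $v$ twice. Its dividing arcs have $2m_j+1$ endpoints on face $j$. Call the disk \dfn{vertical} if every dividing arc joins the two faces. If it is not, there is a bypass along $a$ on one face, with middle point off $v$. If $m_0\ne m_1$, there is one on the face with more intersections.

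\begin{lem}\label{vertical}
If both faces of a slab are minimal, all these disks are vertical.
\end{lem}

\begin{proof}
Suppose there is such a bypass. Its attaching arc crosses the annulus around a curve $g\subset\gamma$ and then follows an arc $\delta$ in the positive region to the next dividing curve. If $\delta$ ends on $v$ or on another annulus, the bypass deletes $g$, contrary to minimality. We call such a bypass \dfn{reducing}. So $\delta$ returns to $g$ and divides it into arcs $\lambda$ and $\rho$, and the bypass replaces $g$ by $g'=\delta\cup\rho$.

Cut the positive region along $\delta$, and let $D$ be the component on the $\lambda$ side of the start of $\delta$. An attaching arc that crosses the annulus on this side and continues anywhere in $D$ becomes trivial once the first bypass is attached. So it also carries a bypass; this is bypass rotation \cite{HKM}. Since no bypass is reducing, $D$ borders neither $v$ nor another annulus.

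If $\delta$ returned to the opposite side of $g$, then $D$ and a neighborhood of $g\cup\delta$ would form a closed surface. So that neighborhood is a pair of pants, bounded by $g$, $g'$ and $\delta\cup\lambda$. Let $G$ be its union with $D$. It contains no other curve of $\gamma$, and there are two cases.
\begin{itemize}
\item[I.] One of $g,g'$ is all of $\partial G$, and the other is nonseparating in $G$.
\item[II.] $\partial G=g\cup g'$. Here $G$ has positive genus, since $a$ meets $\gamma$ minimally and so $D$ is not a disk.
\end{itemize}
Work in the slab between the faces carrying $g$ and $g'$, both of which are minimal. Join $\partial\Sigma$ to a curve $b\subset\partial G$ by an arc outside $G$ that meets each curve of $\gamma\setminus g$ at most once. Form a new arc $a'$ from two parallel copies of this arc and a nonseparating arc $\delta'$ in $G$ with both ends on $b$.

\smallskip\noindent
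Case I. Let $z$ be the nonseparating curve, and choose $\delta'$ to cross $z$ once. The face carrying $b$ has more intersections with $a'$, so it has a bypass along $a'$. This bypass is reducing unless it runs along $\delta'$. It therefore replaces $b$ by a curve $z'$ that can be made disjoint from $a'$. In the slab between $z'$ and $z$, the face carrying $z$ has more intersections with $a'$. Consecutive intersections there lie on distinct curves, so we get a reducing bypass. Thus Case I never occurs.

\smallskip\noindent
Case II. The face carrying $b$ has two more intersections with $a'$, so again there is a bypass along $\delta'$. Since $\delta'$ does not separate its positive region, this bypass falls under Case I, which is impossible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rigid}]
Split $Y$ into a neighborhood of a minimal page and the complementary slab. By Lemma~\ref{vertical}, $\gamma$ and its image under the monodromy have the same intersection number with every arc. So $\gamma$ is invariant, and $\xi_\gamma$ is defined.

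When a contact vector field is transverse to all pages and tangent to the binding, both slabs are $I$-invariant \cite[Lemma 3.1]{EV}. Hence for $\xi_\gamma$ too, both slabs are cut into balls by vertical disks. After an isotopy, $\xi$ and $\xi_\gamma$ have the same dividing sets on the splitting surface and on these disks. Giroux flexibility and uniqueness on the tight ball \cite{El2} give a contactomorphism from $\xi$ to $\xi_\gamma$ that is isotopic to the identity and preserves $R$.

Suppose a curve of $\gamma$ lies in a shell, or projects to a contractible curve in the base annulus of $P$. Its torus bounds a solid torus containing at most one component of $Z$, and the Lutz twist creates an overtwisted disk there. This contradicts the hypothesis. So all the tori are isotopic through unions of fibers in $P$ to parallel copies of $T$. Therefore $\xi_\gamma$ is isotopic, relative to $Z$, to some $\xi_n$.
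\end{proof}

\subsection{The link}

From now on $R$ and its sublinks denote Legendrian approximations, chosen so that the approximation of $f(A)$ is the image of that of $A$. Put
$$(a_0,a_1,a_2,a_3)=(A,A',A,f(A)),\qquad b_j=R\setminus(a_j\cup a_{j+1})\quad(j=0,1,2).$$

\begin{lem}\label{loop}
There are Legendrian links $L_0,L_1,L_2$ and $L_3=f(L_0)$ in the interior of $U$, each with six groups, such that for $j=0,1,2$:
\begin{enumerate}
\item in $L_j$ we have $A^j=a_j$ and $A^{j+1}=a_{j+1}$, and $E^j$ is a small Legendrian perturbation of $b_j$;
\item $L_j$ is smoothly isotopic to $L_{j+1}$ in $U$ by an isotopy fixing $A^{j+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $f_t$ be an isotopy of embeddings from the identity to $f$. The path $f_{1-t}(A)$ carries $a_3$ to $a_0$. Homotop it to a finite sequence of steps, each pushing an arc across an embedded disk. Before each step, put $a_2$ in general position and push it off the disk by finger moves that avoid $a_1$.

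This gives an isotopy of $a_2$ that avoids both the moving link $a_3$ and the fixed link $a_1$. Extend it to ambient isotopies in two ways: $g_t$ carries $a_3$ along its path, and $h_t$ fixes $a_1$. Define $L_0$ by
$$A^0=a_0,\quad A^1=a_1,\quad A^2=g_1(a_2)=h_1(a_2),$$
$$E^0=b_0,\quad E^1=h_1(b_1),\quad E^2=g_1(b_2),$$
after perturbing the $b_j$ to make these disjoint. Put $L_1=h_1^{-1}(L_0)$ and $L_2=g_1^{-1}(L_0)$.

The isotopies $h_t^{-1}$ and $g_t^{-1}h_t$ give (2) for $j=0,1$. The isotopy $f_tg_t$ takes $L_2$ to $f(L_0)$ and moves $a_3$ through a contractible loop of embeddings. By isotopy extension it can be changed to fix $a_3$. Finally, replace the components of $L_0,L_1,L_2$ that are not yet Legendrian by Legendrian approximations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{counter}]
(1) Let $L=L_0$. Use $L_j$ at position $4j$. At position $4j+2$ only $A^{j+1}$ is held, and we pass from $L_j$ to $L_{j+1}$ by applying Theorem~\ref{ft} in $U\setminus a_{j+1}$.

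We check that the net stabilization counts from $L_0$ to $f(L_0)$ vanish. Measure framings by a smooth embedding of $U$ in $S^3$. Measure rotation numbers by a trivialization of $\zeta|_U$, which exists because $\zeta$ is transverse to $\partial U$. The embedding $f$ preserves these framings because it is isotopic to the identity. It preserves the homotopy class of the trivialization because it is the identity near a boundary torus of $U\cong T^2\times[0,1]$. So each component $x$ has the same invariants as $f(x)$, and the counts vanish.

We can therefore choose the initial excesses so that $A^j$, $E^j$ and $A^{j+1}$ have excess 0 in $L_j$. Continue the run by applying powers of $f$. It is periodic in its stabilization counts, so some $N$ bounds them. Finally, $L(u)=f^u(L)$.

(2) Identify $A^j\cup E^j\cup A^{j+1}$ with $R$ in $L_j$, and carry the page along all moves. The push-off of this sublink then always satisfies
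\begin{equation}\label{sl}
\slk+\chi(\Sigma)=2\sum e(x),
\end{equation}
where the sum is over its components.

We show by induction along a run that if $4j-4\le\omega\le4j$, then each component $x$ of $A^j$ has the following property:
\begin{center}
$e(x)=0$, \ $Y\setminus x^\pitchfork$ is universally tight, \ and \ $\nu(x^\pitchfork)=\lfloor j/3\rfloor\ge0$.
\end{center}
This holds at the start by Lemma~\ref{nu}.

Among moves, only a positive stabilization or destabilization of $x$ can affect the property. The first would make $e(x)$ negative. For the second, suppose $x=S_+(x')$. Then $x^\pitchfork$ is also the push-off of $S_-S_+(x')$, so its complement contains an incompressible layer of type $(1,1)$. This contradicts universal tightness.

A new group $A^j$ or $A^{j+1}$ becomes held only on arrival at position $4j$, and the other of the two already has the property. All terms on the right of (\ref{sl}) are then nonnegative, so Proposition~\ref{rigid} applies. It shows that all those terms vanish. With Lemma~\ref{nu} it gives universal tightness and $\nu\ge0$ for both groups. It also shows that $\nu$ increases from $A^j$ to $A^{j+1}$ by 1 if $j\equiv2\pmod3$, and by 0 otherwise. This completes the induction.

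At position $-4$ we would have $\lfloor-1/3\rfloor\ge0$, so that position is never reached. At every position some $A^j$ is held, and each of its two components has tight complement. So the link is robust.

(3) The argument just given for moves proves the first claim. For the second, $A^0$ is smoothly isotopic to a Legendrian link missing an overtwisted disk. Apply Theorem~\ref{ft} and enlarge $N$.
\end{proof}

\section{Machines and tightness}

Fix the objects of Theorem~\ref{counter} once and for all. They do not depend on the machine. In this section we construct a network $\mathcal N(u)$ from a machine and a vector $u\in\N^d$, and we prove:

\begin{thm}\label{simulate}
The closure of $\mathcal N(u)$ is overtwisted if and only if the machine accepts $u$.
\end{thm}

\subsection{The network}

Divide each edge of the machine into twelve, obtaining a graph $H$. Assign to each vertex a position modulo 12 for each counter. Along an edge labeled $i$ the $i$th position runs through $0,1,\dots,12$, and all other positions are 0.

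Take a Boolean variable for each vertex of $H$ and for each of the six groups of each counter. A vertex prescribes values to the group variables: 0 for held groups and 1 for the rest. The prescriptions of adjacent vertices differ in exactly one variable. Forbid the following partial assignments:
\begin{itemize}
\item all vertex variables are 0;
\item two given nonadjacent vertices are both 1;
\item a vertex $q$ is 1, a group variable $y$ differs from the value prescribed by $q$, and all neighbors of $q$ that prescribe the other value of $y$ are 0.
\end{itemize}
Call a full assignment \dfn{admissible} if it extends none of these. In an admissible assignment, either one vertex or two adjacent vertices are 1, and the group variables are as prescribed by one of them. Join admissible assignments that differ in one variable. The resulting graph $H'$ is $H$ with each edge divided into three. Let $w_0$ be the assignment corresponding to the start vertex.

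The pieces of $\mathcal N(u)$ are a counter $(Y,\xi_0,L(u_i))$ for each $i$, a \dfn{target} $(Y,\xi_0,A^0)$, a switch for each variable, and the accounts. Each group of a counter is governed by its own variable. The target is governed by the variable of the accept vertex. There are two kinds of chains, and each switch has as many components as they require.
\begin{enumerate}
\item Each component $x$ of a counter or of the target is chained to a direct component of the switch governing it, and to an account. The total excess is 0.
\item Each forbidden partial assignment has a chain, its \dfn{lock}. The lock contains an account and one switch component for each variable involved. This component is direct if the forbidden value is 0 and reversed if it is 1. The total excess is 1.
\end{enumerate}
Each switch starts in the setting given by $w_0$. Each account starts as $S_+^pS_-^N(J_-)$, with excess $-p$, where $p$ is chosen to give the stated total. In the first kind of chain $p\ge0$ by Theorem~\ref{counter}(1). In a lock $p\ge0$ because $w_0$ is admissible, so some member has excess $N$.

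Transfers preserve the total excess of a chain. An account always has $e\le0$, because $J_-$ has the maximal self-linking number.

\subsection{Proof of Theorem~\ref{simulate}}

Suppose the machine accepts $u$. Follow an accepting walk through $H'$, moving each counter forwards or backwards along the run of Theorem~\ref{counter}(1). To change a variable $y$, stabilize its switch to the neutral form and then destabilize it to the other setting.

We make each move a transfer with the account of its chain. This is possible as long as the account keeps a nonnegative number of stabilizations of each sign. For negative stabilizations that follows from Theorem~\ref{counter}(1). While all switches are in a setting, the check for positive stabilizations is the one made for $w_0$.

Now suppose the switch of $y$ is between settings. The components it governs have $e\ge0$, since $y=0$ just before or just after. Both of these assignments are admissible, so each forbidden partial assignment disagrees with them in some variable other than $y$. That variable gives the lock a member of excess $N$. So all the transfers are possible.

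At the end of the walk the switch governing the target is in setting 1. By Theorem~\ref{counter}(3), further transfers give the target an overtwisted complement. By Theorem~\ref{glue}(1) the closure is overtwisted.

\smallskip
Now suppose the machine does not accept $u$. Given a state of $\mathcal N(u)^-$, let $\Phi$ be the set of assignments satisfying two conditions. A variable must be 1 if its switch has a direct component of positive excess. It must be 0 if its switch has a reversed component of positive excess. By Proposition~\ref{switch}, $\Phi$ is a nonempty face of the cube. It has three further properties.
\begin{itemize}
\item[(a)] Every $w\in\Phi$ is admissible. Indeed, each lock has a switch component of positive excess, which excludes the corresponding partial assignment. As $H'$ has no 4-cycles, $\Phi$ is a vertex or an edge of $H'$.
\item[(b)] If $w\in\Phi$ and $w(y)=0$, every component governed by $y$ has $e\ge0$. Indeed, the other two members of its chain have $e\le0$.
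\item[(c)] The faces before and after a transfer intersect. Indeed, at most one component of each switch changes, so by Proposition~\ref{switch} no variable is forced first to one value and then to the other.
\end{itemize}

Take any sequence of transfers. For each one, choose an assignment in the intersection given by (c). By (a) these assignments form a walk in $H'$ starting at $w_0$, possibly with pauses. Let the $i$th counter start at position $12u_i$ and follow this walk. By (b) it performs a run. Preceded by the run from position 0 to $12u_i$, this is a run to which Theorem~\ref{counter}(2) applies. So the counter stays robust and its position stays above $-4$.

At a vertex of the machine, the position is 12 times the value of the corresponding counter. That value is therefore nonnegative. Since the machine does not accept $u$, the walk never reaches the tail of the edge leading to the accept vertex. So the variable of the accept vertex stays 0, and the target stays robust by (b) and Theorem~\ref{counter}(3).

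The remaining pieces lie in the tight $S^3$. Thus every state is robust, and the closure is tight by Theorem~\ref{glue}(2). \qed

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem A]
By Theorems~\ref{mm} and \ref{simulate}, and since EXPSPACE is closed under complement, it remains to produce a diagram from a machine in polynomial time. Connected sum with the tight $S^1\times S^2$ does not affect tightness \cite{Co1}, so we allow extra summands of this kind.

There are polynomially many variables, chains and components. The counters and the target of $\mathcal N(0)$ are fixed Legendrian links in fixed diagrams. A switch in either setting consists of parallel copies of a fixed front, with one full twist and some zigzags. An account is a fixed front with polynomially many zigzags.

Draw all the pieces side by side. For each pair of consecutive members of a chain, add a contact 1-handle, drawn as $(+1)$-surgery on an unknot with $\tb=-1$. Join the two members by a Legendrian band passing once over it. This draws the sum, up to the extra summands, in polynomial size.

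The closure is obtained by replacing a standard solid torus $V$ around each component by one fixed contact manifold. We claim this replacement is contact $(\pm1)$-surgery on a fixed Legendrian link in $V$. Regard $V$ as the exterior of the unknot $O$ with $\tb=-1$. The replacement turns $(S^3,O)$ into a closed contact manifold with a Legendrian knot $O'$. Put $O$ and $O'$ on pages of supporting open books as nonseparating curves, and stabilize until the pages are diffeomorphic by a map matching the curves. The monodromies differ by Dehn twists along nonseparating curves. These twists are realized by contact surgeries on other pages, away from $O$, which proves the claim.

Drawing this fixed satellite along each component finishes the diagram.
\end{proof}

\begin{proof}[Proof of Corollary B]
By \cite{El1}, a contact manifold is overtwisted exactly when it is contactomorphic to its connected sum with the overtwisted $S^3$ in the standard homotopy class. So the contactomorphism problem is EXPSPACE-hard as well. Parts (1) and (2) now follow from the space hierarchy theorem.

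If (3) failed for a given $\epsilon$, a search through diagrams of size less than $2^{n^\epsilon}$ would decide contactomorphism. By Savitch's theorem it could be done in space $2^{O(n^\epsilon)}$. For small $\epsilon$ this contradicts (1).
\end{proof}

\begin{proof}[Proof of Theorem C]
By Dickson's lemma $I$ has finitely many minimal elements. For each of them, take a path from the start vertex that subtracts it. Let all these paths end at the tail of the final edge. This machine accepts exactly the elements of $I$.

Let $T_i$ be the copy of $T$ in the $i$th counter of $\mathcal N(0)$. By Theorem~\ref{counter}(1), the closure of $\mathcal N(u)$ is obtained from that of $\mathcal N(0)$ by $u_i$ Lutz twists along each $T_i$. Now apply Theorem~\ref{simulate}.
\end{proof}

\end{document}
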